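\documentclass[a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand\thesection{\S\arabic{section}}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\renewcommand\thetheorem{\arabic{section}.\arabic{theorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Open problem}
\renewcommand\qedsymbol{\textit{q.e.d.}}

\newcommand\G{\mathcal G}
\newcommand\TG{\mathcal T(\mathcal G)}
\newcommand\cA{\mathcal A}
\newcommand\cO{\mathcal O}
\newcommand\nZ{\mathbb Z}
\newcommand\nQ{\mathbb Q}
\newcommand\nR{\mathbb R}
\newcommand\nC{\mathbb C}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\Hom{Hom}

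\begin{document}

\title{A cohomological criterion for\\Tannaka duality of proper Lie groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\G$ be a proper Lie groupoid with compact orbit space. We show that $\G$ is isomorphic to its Tannakian bidual $\TG$ if, and only if, some class in $H^4(B\G;\nR)$ is positive definite on every isotropy Lie algebra. We deduce that $\TG$ is a Lie groupoid if, and only if, such a class exists on the quotient of $\G$ by its largest normal bundle of tori, and in that case we determine $\TG$. The proof rests on a theorem about unitary groups which also settles when two compact Lie groups can be amalgamated over a common closed subgroup.
\end{abstract}

\section*{Introduction}

A compact group can be recovered from its finite dimensional representations. Trentinaglia \cite{T1} asked how much of this survives for a proper Lie groupoid $\G$ and its representations on vector bundles. From these he built a groupoid $\TG$, the \emph{Tannakian bidual}, with a surjective homomorphism $\pi:\G\to\TG$. His main theorem says that $\TG$ is a Lie groupoid exactly when $\G$ has enough effective representations. Likewise, $\pi$ is an isomorphism (one calls $\G$ \emph{reflexive}) exactly when representations separate isotropic arrows. To apply either criterion, one must already know which representations exist.

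Effective representations are known to exist for regular groupoids \cite{T1} and when all orbits have codimension at most two \cite{T2}. For finite isotropy groups, Pardon \cite{Pa}, extending work of L\"uck and Oliver \cite{LO}, proved that faithful representations exist under mild finiteness conditions. Becerra and Lupercio \cite{BL} have since given another proof, with explicit ranks. Isotropy groups of positive dimension bring obstructions; see \cite[2.10]{T1}, \cite{JM} and \cite{TXL}. Pardon conjectured that the existence of enough vector bundles is then a purely cohomological question \cite[Remark 1.7]{Pa}, without proposing a condition. We find the condition, for all proper Lie groupoids with compact orbit space.

For a compact Lie group $H$, a class in $H^4(BH;\nR)$ is an invariant quadratic form on the Lie algebra. We call $q\in H^4(B\G;\nR)$ a \emph{polarization} if its restriction to each isotropy group is positive definite. Our main results follow. In them, $\G$ is proper and its orbit space is compact and connected.

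\smallskip
\textbf{Theorem \ref{reflexive}.} \emph{$\G$ is reflexive if, and only if, it admits a polarization. This is also equivalent to $\G$ being Morita equivalent to the action groupoid of a unitary group on a compact manifold.}

\smallskip
\textbullet\ Among the normal bundles of tori in $\G$ there is a largest one, $Z(\G)$. It gives a criterion for the smoothness of the bidual in which no representation appears.

\smallskip
\textbf{Theorem \ref{main}.} \emph{$\TG$ is a Lie groupoid if, and only if, $\G/Z(\G)$ admits a polarization. In that case $\TG\cong\G/N$, where $N$ is the smallest normal bundle of tori whose quotient admits a polarization.}

\smallskip
\textbullet\ Both theorems come from a statement about groups.

\smallskip
\textbf{Theorem \ref{matching}.} \emph{If two embeddings $\alpha,\beta$ of a compact Lie group into $U(n)$ have the same trace form, then $W\circ\alpha\cong W\circ\beta$ for some faithful representation $W$ of $U(n)$.}

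\smallskip
It follows that two compact Lie groups can be amalgamated over a closed subgroup $H$ as soon as they have invariant inner products which agree on $H$ (Corollary \ref{amalgam}). This problem, and the plan of solving it by matching characters, are due to Bergman \cite{Be}. Thom \cite{Th} recently settled the cases $H=S^1$, $SU(2)$, $SO(3)$ by a different method, and records the case $H=SU(n)$, $n\ge3$, as open.

We owe two further ideas to earlier work. Positive definite classes of degree four are used on algebraic stacks, for another purpose, by Halpern-Leistner \cite{HL}. The method of extending a bundle one cell at a time while controlling its Chern character is Pardon's \cite{Pa}; tensor operations are used to kill the obstructions in \cite{BL}. Unlike the criteria of \cite{T1}, ours assume a compact orbit space. Example \ref{noncompact} shows that Theorem \ref{reflexive} fails without this assumption.

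\tableofcontents

\section{Polarizations}\label{sec:pol}

Unless stated otherwise, $\G$ is a proper Lie groupoid over $M$ with compact, connected orbit space. (Connectedness is a convenience: there are finitely many components, and they can be treated separately.) Representations are complex, of finite constant rank, and carry invariant Hermitian metrics. A representation is \emph{faithful} if it is injective on each isotropy group. If $E$ has rank $n$ and $W$ is a representation of $U(n)$, then $W(E)$ is the associated bundle. It is faithful when $E$ and $W$ are. We write $mE$ for the sum of $m$ copies of $E$.

By the linearization theorem \cite{Zu,CS}, each $x\in M$ is the origin of a \emph{linear slice} $V\subset M$. This means that $\G|_V\cong G\ltimes V$, where $G=\G_x$ acts orthogonally on $V$ by its representation on the normal space to the orbit, that $\G\cdot V$ is open, and that $\G|_V\to\G|_{\G\cdot V}$ is a Morita equivalence. Finitely many sets $\G\cdot V$ cover $M$. Every $G$-vector bundle on $V$ is a product $V\times E_0$. Hence any representation $\varrho$ of $\G$ satisfies
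\begin{equation}\label{ker}
\Ker\varrho_v=G_v\cap\Ker\varrho_0\qquad(v\in V).
\end{equation}

The arrows of $\TG$ from $x$ to $x'$ are the self-conjugate, tensor preserving natural transformations between the fibre functors $E\mapsto E_x$ and $E\mapsto E_{x'}$. The kernel of $\pi$ is the intersection of the kernels of all representations. We need only the following facts about $\TG$.

\begin{theorem}[{Trentinaglia \cite[2.5, 2.9, 4.10, 4.11]{T1}}]\label{known}
The homomorphism $\pi$ is surjective. It is an isomorphism if, and only if, for each $x$ some representation is injective on $\G_x$. The bidual is a Lie groupoid if, and only if, for each $x$ there is a representation whose kernel at $x$ acts trivially on the normal space to the orbit. In that case $\pi$ is a submersion.
\end{theorem}

Let $B\G$ be the fat realization of the nerve. For an invariant subset $A\subset M$, put $H^*_\G(A)=H^*(B(\G|_A);\nQ)$, and similarly for pairs. This cohomology is invariant under Morita equivalences of topological groupoids, and for action groupoids it is Borel equivariant cohomology \cite{No}. A continuous representation $E$ gives a vector bundle on the classifying space. We put
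\[
q(E)=2\ch_2(E)=c_1(E)^2-2c_2(E).
\]

Let $H$ be a compact Lie group with Lie algebra $\mathfrak h$. By Chern--Weil theory, $H^*(BH;\nR)$ is the algebra of $H$-invariant polynomials on $\mathfrak h$, with linear forms in degree two. The rational classes are the polynomials which are rational on the cocharacter lattice of a maximal torus. For a representation $\alpha$ of $H$, the class $q(\alpha)$ is the \emph{trace form} $\xi\mapsto-\operatorname{tr}(d\alpha(\xi)^2)$. It is positive definite if $\alpha$ has finite kernel.

\begin{definition}
A \emph{polarization} of $\G$ is a class in $H^4(B\G;\nR)$ whose restriction to $B\G_x$ is positive definite for every $x\in M$. If there is one, $\G$ is \emph{polarizable}.
\end{definition}

\begin{lemma}\label{rational}
A polarizable groupoid has a rational polarization.
\end{lemma}
\begin{proof}
On a linear slice we have $H^*_G(V)=H^*(BG)$, so positivity at the origin implies positivity on $\G\cdot V$. Thus only finitely many isotropy groups $G_i$ need to be checked. For $k=\nQ$ or $\nR$, the image of $H^4(B\G;k)$ in $\bigoplus H^4(BG_i;k)$ is the annihilator of the kernel of $\bigoplus H_4(BG_i;\nQ)\to H_4(B\G;\nQ)$. So the rational image is dense in the real one, and positivity is an open condition.
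\end{proof}

\begin{lemma}\label{point}
Every positive definite $q\in H^4(BH;\nQ)$ has a positive integer multiple which is the trace form of a faithful representation of $H$.
\end{lemma}
\begin{proof}
Choose a faithful $\alpha$ and a rational $\varepsilon>0$ such that $q'=q-\varepsilon q(\alpha)$ is positive definite. It suffices to find a representation whose trace form is a positive multiple of $q'$. Suppose $H$ is connected. Then $q'$ is a sum of forms on the centre and on the simple ideals of $\mathfrak h$. Diagonalizing the first over $\nQ$ writes it as a positive rational combination of trace forms of characters. The others are positive rational multiples of the trace forms of the adjoint actions on those ideals. This proves the claim. In general, induce from the identity component; since $q'$ is $H$-invariant, this multiplies the trace form by the number of components.
\end{proof}

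\section{Matching two embeddings of a compact group}\label{sec:match}

This section is independent of groupoids. Its purpose is to prove the following.

\begin{theorem}\label{matching}
Let $H$ be a compact Lie group and $\alpha,\beta:H\to U(n)$ injective homomorphisms with $q(\alpha)=q(\beta)$. There is a faithful representation $W$ of $U(n)$ such that $W\circ\alpha\cong W\circ\beta$.
\end{theorem}

Let $T\subset U(n)$ be the diagonal torus. We write its elements as $z=e^{ix}$, $x\in\nR^n$, and its characters as $z^\mu$, $\mu\in\nZ^n$. The space $\nR^n$ carries its standard inner product, and the symmetric group $\mathfrak S_n$ permutes the coordinates. A vector is \emph{dominant} if its coordinates are nonincreasing. For dominant $\lambda\in\nZ^n$, let $\chi_\lambda$ be the irreducible character with highest weight $\lambda$.

\begin{definition}
A \emph{system} $\Sigma$ is a finite set of pairs $(\alpha,\beta)$. Each pair consists of two injective homomorphisms from a compact abelian Lie group $C$, depending on the pair, into $T$, which induce the same inner product on the Lie algebra of $C$. A \emph{solution} is a symmetric Laurent polynomial $f$, with complex coefficients, such that $f\circ\alpha=f\circ\beta$ for every pair. The solutions form an algebra $\cA$. A representation of $U(n)$ \emph{solves} $\Sigma$ if its character lies in $\cA$.
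\end{definition}

\begin{proposition}\label{system}
Every system is solved by a faithful representation.
\end{proposition}

This implies Theorem \ref{matching}. Indeed, every element of $H$ is conjugate into one of finitely many closed abelian subgroups, the Cartan subgroups \cite[IV.4]{BtD}. Diagonalizing $\alpha$ and $\beta$ on each of them gives a system. If $W$ solves it, then $W\circ\alpha$ and $W\circ\beta$ have the same character.

We prove the proposition by induction on the largest dimension of the groups $C$. We take this to be $-1$ for the empty system, which is solved by $\nC^n$. \emph{Until the end of the proof, $\Sigma$ is a fixed nonempty system, and the proposition is assumed for systems of smaller dimension.}

The difficulty is to make the coefficients of all the $\chi_\lambda$ nonnegative. The inductive hypothesis will let us trade a negative coefficient for errors at much smaller weights. The errors which remain near the origin will be absorbed by a Gaussian.

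\subsection*{Families attached to a direction}

Fix a unit vector $\xi\in\nR^n$. Constants in this subsection may depend on $\Sigma$ and $\xi$. Let $S\subset T$ be the closure of the one-parameter subgroup generated by $\xi$, and $\mathfrak s\subset\nR^n$ its Lie algebra. The inner product identifies the character group $\widehat S$ with a lattice in $\mathfrak s$, which contains $\mathfrak s\cap\nZ^n$ with finite index.

Let $\cO$ be the set of homomorphisms $\iota:S\to T$ whose differential $\iota_*$ is isometric. It is finite, because $\iota_*$ sends a basis of $\mathfrak s\cap\nZ^n$ to integer vectors of prescribed lengths. It contains the inclusion $\iota_0$, and $\mathfrak S_n$ acts on it. The unit vector $\xi_\iota=\iota_*\xi$ determines $\iota$. Let $L_\iota\subset U(n)$ be the centralizer of $\xi_\iota$, which is also that of $\iota(S)$. We call $\langle\mu,\xi_\iota\rangle$ the \emph{height} of a weight $\mu$ of $L_\iota$.

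An \emph{edge} is a triple $(\alpha,\beta,\eta)$, where $(\alpha,\beta)\in\Sigma$ and $\eta:S\to C$ is a homomorphism with $\alpha\eta\in\cO$, or equivalently $\beta\eta\in\cO$. There are finitely many edges. A collection $(e_\iota)_{\iota\in\cO}$ of Laurent polynomials is \emph{compatible} if
\[
e_{w\iota}=w\,e_\iota\quad(w\in\mathfrak S_n),\qquad
e_{\alpha\eta}\circ\alpha=e_{\beta\eta}\circ\beta\quad\text{on $C$, for every edge.}
\]
A \emph{family} is a collection of $L_\iota$-modules $E_\iota$ whose characters are compatible. Sums and products of compatible collections are compatible. If $E$ is a family and $\varphi$ a polynomial in one variable, the products $\prod_u\varphi(z^u)$, over the weights $u$ of $E_\iota$ counted with multiplicity, are compatible too.

Choose $m\ge1$ annihilating the component groups of all the $C$, and put $\Gamma=m(\mathfrak s\cap\nZ^n)\subset\widehat S$. For $\sigma\in\Gamma$, the integer vector $\iota_*\sigma$ is central in the Lie algebra of $L_\iota$. So $z^{\iota_*\sigma}$ extends to a character $\theta^\sigma_\iota$ of $L_\iota$, and $\theta^\sigma_\iota\circ\iota=\sigma$. These characters form a family. Indeed, for an edge, $z^{\alpha_*\eta_*\sigma/m}\circ\alpha$ and $z^{\beta_*\eta_*\sigma/m}\circ\beta$ have the same differential, so their $m$-th powers agree on $C$.

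\begin{lemma}\label{family}
There is a constant $c$ with the following property. Let $\iota_1\in\cO$, $\lambda\in\nZ^n$ and $h=\langle\lambda,\xi_{\iota_1}\rangle$. Then there is a family $E$ such that:
\begin{itemize}
\item[(i)] $E_{\iota_1}$ contains the irreducible $L_{\iota_1}$-module with extremal weight $\lambda$;
\item[(ii)] each weight $\mu$ of each $E_\iota$ has height $h$, and $|\mu-h\xi_\iota|\le c\,(1+|\lambda-h\xi_{\iota_1}|)$;
\item[(iii)] $\dim E_\iota\le(2+|\lambda|)^c$ for all $\iota$.
\end{itemize}
\end{lemma}
\begin{proof}
For an edge, the characters $\theta^\sigma_{\alpha\eta}\circ\alpha$ define a homomorphism $C\to\Hom(\Gamma,U(1))$. Let $C'$ be its kernel. Its composite with $\eta$ is the natural surjection $S\to\Hom(\Gamma,U(1))$, whose kernel $F$ is finite. Hence
\[
C=\eta(S)\,C',\qquad \eta(F)\subset C',\qquad \dim C'<\dim C.
\]
The pairs $(\alpha|_{C'},\beta|_{C'})$, one for each edge, form a system $\Sigma'$ of smaller dimension.

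Suppose $W$ solves $\Sigma'$, and let $\tau\in\widehat S$. Write $W_{\iota,\tau}$ for the subspace of $W$ on which $S$ acts, through $\iota$, by $\tau$. Define $L_\iota$-modules
\[
W[\tau]_\iota=\bigoplus_{\sigma\in\Gamma}W_{\iota,\tau-\sigma}\otimes\theta^\sigma_\iota .
\]
They form a family. Symmetry under $\mathfrak S_n$ is clear. For an edge, $S$ acts by the scalar $\tau$ on both $W[\tau]_{\alpha\eta}$ and $W[\tau]_{\beta\eta}$. As $C'$-modules, these two spaces are the parts of $W\circ\alpha$ and $W\circ\beta$ on which $F$ acts by $\tau|_F$, and so they are isomorphic. They are therefore isomorphic as $C$-modules. Note that each weight of $W[\tau]_\iota$ has the form $\iota_*\tau+v$, where $v$ is the component orthogonal to $\iota_*\mathfrak s$ of a weight of $W$.

Now write $\lambda=\iota_{1*}\tau+\lambda^\perp$, with $\tau\in\widehat S$ and $\lambda^\perp$ orthogonal to $\iota_{1*}\mathfrak s$. Then
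\begin{equation}\label{pyth}
h=\langle\tau,\xi\rangle,\qquad|\lambda-h\xi_{\iota_1}|^2=|\tau-h\xi|^2+|\lambda^\perp|^2 .
\end{equation}
Choose $\sigma\in\Gamma$ at bounded distance from $\tau$, and put $\lambda'=\lambda-\iota_{1*}\sigma$. The irreducible $U(n)$-module $V$ with extremal weight $\lambda'$ contains the irreducible $L_{\iota_1}$-module with that extremal weight. It occurs in a tensor product of $O(1+|\lambda^\perp|)$ factors of the form $\bigwedge^i\nC^n$ or $\det^{-1}$.

By induction, $\Sigma'$ is solved by a faithful $W_0:U(n)\to U(N)$, which we fix once and for all. After adding to it its dual and a trivial module, we may assume that every irreducible module occurs in one of its tensor powers \cite[III.4]{BtD}. So $V$ occurs in $W_0^{\otimes l}$ for some $l=O(1+|\lambda^\perp|)$. It therefore occurs in an irreducible $U(N)$-submodule $W$ of that power. This $W$ solves $\Sigma'$, because $W_0\alpha$ and $W_0\beta$ are conjugate in $U(N)$ on each $C'$. Its weights have length $O(l)$, and $\dim W\le(l+N)^{N^2}$ by Weyl's dimension formula. By (\ref{pyth}), the family $E=W[\tau]$ has the required properties.
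\end{proof}

Let $\mathfrak n_\iota\subset\mathfrak{gl}_n(\nC)$ be the sum of the root spaces of negative height. It is an $L_\iota$-module. Adding up finitely many families from Lemma \ref{family}, we fix a family $U$ and a number $a>0$ such that:
\begin{itemize}
\item all weights of each $U_\iota$ have height at most $-a$;
\item each $U_\iota$ contains $\mathfrak n_\iota$;
\item if $\gamma:C\to T$ is a member of a pair in $\Sigma$ and $\iota(S)\not\subset\gamma(C)$, then some weight of $U_\iota$ is trivial on $\gamma(C)$.
\end{itemize}
The last condition can be met because some character of $T/\gamma(C)$ is nontrivial on $\iota(S)$, and either it or its inverse has negative height. For $k\ge1$ put
\[
D_{\iota,k}=\prod_u(1-z^{ku}),
\]
where $u$ runs over the weights of $U_\iota$. Then
\begin{equation}\label{glue}
\sum_{\iota\in\cO}e_\iota D_{\iota,k}\in\cA\qquad\text{for every compatible collection }(e_\iota).
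\end{equation}
Indeed, the sum is symmetric. On composing it with $\alpha$, all terms vanish except those indexed by $\alpha\eta$ for an edge $(\alpha,\beta,\eta)$. The same holds for $\beta$, and the surviving terms agree by compatibility.

\subsection*{Solutions with a prescribed leading part}

\begin{lemma}\label{finite}
The ring of Laurent polynomials is a finite module over a finitely generated subalgebra of $\cA$.
\end{lemma}
\begin{proof}
Given $\xi$, choose $\sigma\in\Gamma$ at bounded distance from $R\xi$, with $R$ large. By (\ref{glue}), $f=\sum_\iota z^{\iota_*\sigma}D_{\iota,1}$ is a solution. Since $\langle\xi_\iota,\xi\rangle<1$ for $\iota\ne\iota_0$, we have $f=z^\sigma(1+\sum c_vz^v)$, where $\langle v,\xi\rangle<0$ for every $v$ that occurs. Hence
\[
z^\mu=z^{\mu-\sigma}f-\sum c_vz^{\mu+v}.
\]
For all sufficiently long $\mu$ in some open cone around $\xi$, the vectors $\mu-\sigma$ and $\mu+v$ are shorter than $\mu$. Finitely many such cones cover $\nR^n\setminus0$. By induction on the integer $|\mu|^2$, the monomials in some ball generate all others over the algebra generated by the corresponding solutions $f$.
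\end{proof}

Put $\Delta=\prod_{i<j}(1-z_j/z_i)$ and $J(g)=\sum_{w\in\mathfrak S_n}w(g/\Delta)$. By Weyl's character formula, $J(z^\mu)=\chi_\mu$ for dominant $\mu$. For any $\mu$, $J(z^\mu)$ is either zero or $\pm\chi_\nu$, with $|\nu|\le|\mu|+O(1)$.

\begin{lemma}\label{push}
There are constants $r\ge1$, $c>0$ and $0<\kappa<1$ such that, for each dominant $\lambda$ with $|\lambda|>r$, there is a solution
\[
\chi_\lambda+P+\sum_{|\nu|\le\kappa|\lambda|}a_\nu\chi_\nu
\]
in which $P$ is the character of a representation, the $a_\nu$ are integers, and $\sum|a_\nu|\le(2+|\lambda|)^c$.
\end{lemma}
\begin{proof}
Fix a dominant unit vector $\xi$, and write $h=\langle\lambda,\xi\rangle$. By compactness, it suffices to find $\varepsilon>0$ for which we can treat all sufficiently long dominant $\lambda$ in the cone $|\lambda-h\xi|<\varepsilon h$. We may assume $\varepsilon h\ge1$. Put $k=\lceil\varepsilon h\rceil$. Let $E$ be the family given by Lemma \ref{family} for $\iota_0$ and $\lambda$, with characters $e_\iota$, and set
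\[
f_\iota=e_\iota\,\frac{D_{\iota,k}}{D_{\iota,1}}\,D_{\iota,k},\qquad f=\sum_\iota f_\iota .
\]
The middle factor is $\prod_u(1+z^u+\dots+z^{(k-1)u})$, so $f\in\cA$ by (\ref{glue}).

Each $\mathfrak S_n$-orbit in $\cO$ contains exactly one $\iota$ with $\xi_\iota$ dominant, and its stabilizer is the Weyl group of $L_\iota$. For such $\iota$, put $\Delta_\iota=\prod(1-z^u)$, over the weights of $\mathfrak n_\iota$, and $g_\iota=f_\iota\Delta_\iota$. The quotient $\Delta/\Delta_\iota$ is the Weyl denominator of $L_\iota$. So Weyl's formula for $L_\iota$ gives
\[
f=\sum_{\xi_\iota\text{ dominant}}J(g_\iota).
\]
It also shows that $J$ sends the irreducible character of $L_\iota$ with highest weight $\mu$ to $J(z^\mu)$.

By Lemma \ref{family}, the sum of the absolute values of the coefficients of $g_\iota$ is bounded by a fixed power of $2+|\lambda|$. Moreover, each exponent $\mu$ of $g_\iota$ satisfies
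\begin{equation}\label{near}
|\mu-h\xi_\iota|\le c_1\varepsilon h,
\end{equation}
with $c_1$ independent of $\varepsilon$ and $\lambda$. Write $g_\iota=g_\iota'+g_\iota''$, where $g_\iota'$ collects the terms of height greater than $h-ak$.

Expanded by decreasing height, $\Delta_\iota/D_{\iota,1}$ is the character of the symmetric algebra $\operatorname{Sym}(U_\iota/\mathfrak n_\iota)$. All terms of $D_{\iota,k}^2-1$ have height at most $-ak$. Hence $g_\iota'$ is the character of the part of $E_\iota\otimes\operatorname{Sym}(U_\iota/\mathfrak n_\iota)$ of height greater than $h-ak$. This is an $L_\iota$-module containing $E_\iota$. If $\varepsilon$ is small, then by (\ref{near}) its weights pair positively with all roots of positive height. Its highest weights are thus dominant for $U(n)$, and $J(g_\iota')$ is the character of a representation. For $\iota=\iota_0$, it contains $\chi_\lambda$.

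Finally, suppose also that $c_1^2\varepsilon\le a$ and $a\varepsilon<1$. Each exponent $\mu$ of $g_\iota''$ satisfies
\[
|\mu|^2=|\mu-h\xi_\iota|^2+2h\langle\mu,\xi_\iota\rangle-h^2
\le(1-2a\varepsilon+c_1^2\varepsilon^2)h^2\le(1-a\varepsilon)|\lambda|^2 .
\]
So the terms $J(g_\iota'')$ make up a sum $\sum a_\nu\chi_\nu$ of the required kind.
\end{proof}

\subsection*{Approximation of Gaussians}

Let $\mathcal B$ be the Banach algebra of functions $f=\sum\hat f(\mu)z^\mu$ on $T$ for which
\[
\|f\|=\sum_\mu|\hat f(\mu)|\,e^{\sqrt{|\mu|}}
\]
is finite, and let $\overline{\cA}$ be the closure of $\cA$ in it. Put $\Theta_t=\sum_\mu e^{-|\mu|^2/4t}z^\mu$. Below, $c$ and $c'$ are positive constants which may change from line to line.

\begin{lemma}\label{gauss}
The distance in $\mathcal B$ from $\Theta_t$ to $\cA$ is $O(e^{-ct})$ as $t\to\infty$.
\end{lemma}
\begin{proof}
\emph{Step 1: near the identity, $|x|^2$ is an analytic function of solutions.} The algebra $\cA$ is closed under complex conjugation of functions on $T$. By Lemma \ref{finite}, there are real valued solutions $p=(p_1,\dots,p_l)$, with $p(1)=0$, which define a finite morphism from the complexification $T_\nC$ to $\nC^l$. For this step, add to $\Sigma$ the pairs $(\mathrm{id}_T,w)$, $w\in\mathfrak S_n$. We then have an exact sequence
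\[
0\longrightarrow\cA\longrightarrow\nC[T_\nC]\xrightarrow{\ \alpha^*-\beta^*\ }\bigoplus_{(\alpha,\beta)}\nC[C_\nC]
\]
of modules over $\nC[y_1,\dots,y_l]$, acting through $p$ and $p\alpha=p\beta$.

We use two standard facts \cite[Exp.~XII]{SGA}. The ring $\nC\{y\}$ of convergent power series is flat over $\nC[y]$. For a finite morphism $Y\to\nC^l$, the ring $\nC[Y]\otimes_{\nC[y]}\nC\{y\}$ is the product of the rings of holomorphic germs at the points of $Y$ over $0$. So, if a tuple of germs at the points of $p^{-1}(0)\subset T_\nC$ is killed by every $\alpha^*-\beta^*$, then it is a finite sum $\sum a_j\,g_j(p)$ with $a_j\in\cA$ and $g_j\in\nC\{y\}$.

Take the germ $x_1^2+\dots+x_n^2$ at the identity, and the constant $1$ at the other points. This tuple is killed by $\alpha^*-\beta^*$, because $\alpha$ and $\beta$ are injective on $C_\nC$ and induce the same inner product. We obtain a function $Q=\operatorname{Re}\sum a_jg_j(p)$, defined near $p^{-1}(0)\cap T$. It equals $|x|^2$ near the identity and $1$ near the other points of this finite set.

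\emph{Step 2: functional calculus.} Call a smooth function \emph{Gevrey} if its derivatives $\partial^\gamma$ are locally bounded by $c'^{\,|\gamma|+1}(\gamma!)^{4/3}$. This class contains the real analytic functions and cutoff functions, and is closed under products and composition. A compactly supported Gevrey function $\Phi$ satisfies $|\hat\Phi(y)|\le c'e^{-c|y|^{3/4}}$; see \cite[Ch.~1]{Ro}.

Let $b$ be a tuple of real valued solutions. For real $y$, the exponential series shows that $e^{i\langle y,b\rangle}\in\overline{\cA}$. The $\mu$-th Fourier coefficient of this function is bounded by $1$ and, by a shift of contour, also by $e^{c'|y|-|\mu|}$. Using the first bound for $|\mu|\le2c'|y|$ and the second elsewhere gives $\|e^{i\langle y,b\rangle}\|\le e^{O(1+\sqrt{|y|})}$. The Fourier inversion integral for $\Phi(b)$ therefore converges in $\mathcal B$, and $\Phi(b)\in\overline{\cA}$. As $b(T)$ is compact, this holds for every Gevrey $\Phi$.

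\emph{Step 3: the estimate.} Let $\varphi$ on $\nR^l$ and $\psi$ on $\nR$ be Gevrey functions with sufficiently small supports, equal to $1$ near zero. The function $b_t=\varphi(p)\psi(Q)e^{-tQ}$, extended by zero, is a Gevrey function of $p$ and of the real and imaginary parts of the $a_j$. So $b_t\in\overline{\cA}$. By Step 1, $b_t$ is the periodization of $\omega(x)e^{-t|x|^2}$, where $\omega$ is a compactly supported Gevrey function which is independent of $t$ and equals $1$ near zero. By Poisson summation, $(4\pi t)^{-n/2}\Theta_t-b_t$ is the periodization of
\[
R_t(x)=(1-\omega(x))\,e^{-t|x|^2}.
\]

On the support of $1-\omega$ we have $|x|\ge\delta$ for some $\delta>0$. There, $\operatorname{Re}\sum(x_j+\zeta_j)^2\ge|x|^2/2$ for complex $\zeta$ with $|\zeta|\le\delta/4$. Cauchy's estimates and the Leibniz rule give, for $t\ge1$,
\[
\|\partial^\gamma R_t\|_{L^1}\le c'^{\,|\gamma|+1}(\gamma!)^{4/3}e^{-ct}.
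\]
Integrating by parts and optimizing over $\gamma$, we get $|\hat R_t(\mu)|\le c'e^{-ct}e^{-c|\mu|^{3/4}}$. Hence $\|\Theta_t-(4\pi t)^{n/2}b_t\|=O(t^{n/2}e^{-ct})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{system}]
Let $\mathcal R$ be the real span of the $\chi_\lambda$, and $\mathcal R_+$ the cone of their nonnegative combinations. Put
\[
\mathcal K=(\cA\cap\mathcal R)+\mathcal R_+,\qquad u=\sum_{|\lambda|\le r}\chi_\lambda ,
\]
with $r$ as in Lemma \ref{push}. It suffices to show that $-u\in\mathcal K$. For then $u+P\in\cA$ for some $P\in\mathcal R_+$. The linear equations defining $\cA$ have integer coefficients, so there is a solution with the same constituents $\chi_\lambda$ and positive integer coefficients. It is the character of a representation containing $\nC^n$, which is faithful.

In the notation of Lemma \ref{push}, $\sum|a_\nu|\chi_\nu-\chi_\lambda\in\mathcal K$. Iterating this $O(\log(2+|\lambda|))$ times, we obtain
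\begin{equation}\label{unit}
M_\lambda u-\chi_\lambda\in\mathcal K,\qquad M_\lambda=\exp\bigl(c'\log^2(2+|\lambda|)\bigr),
\end{equation}
for all dominant $\lambda$. Suppose $-u\notin\mathcal K$. By (\ref{unit}), $f\mapsto\inf\{s\in\nR: su-f\in\mathcal K\}$ is then a finite sublinear functional on $\mathcal R$, with value $1$ at $u$. The Hahn--Banach theorem gives a linear functional $\Lambda$ below it with $\Lambda(u)=1$. This $\Lambda$ is nonnegative on $\mathcal K$. So it vanishes on $\cA\cap\mathcal R$, and $0\le\Lambda(\chi_\lambda)\le M_\lambda$.

For symmetric $f\in\mathcal B$ and dominant $\lambda$, let $m_\lambda(f)$ be the coefficient of $z^\lambda$ in $f\Delta$. When $f$ is a polynomial, this is the coefficient of $\chi_\lambda$ in $f$. Since $M_\lambda=O(e^{\sqrt{|\lambda|}})$, the formula $\Lambda(f)=\sum m_\lambda(f)\Lambda(\chi_\lambda)$ extends $\Lambda$ continuously to the symmetric elements of $\mathcal B$. The extension vanishes on $\cA$, which is the complex span of $\cA\cap\mathcal R$. By Lemma \ref{gauss}, $\Lambda(\Theta_t)=O(e^{-ct})$.

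On the other hand, the integers $l_i=i-\lambda_i$ are strictly increasing, and Vandermonde's formula gives
\[
m_\lambda(\Theta_t)=\det\bigl[e^{-(j-l_i)^2/4t}\bigr]_{i,j}
=\prod_i e^{(2l_i-l_i^2-i^2)/4t}\prod_{i<j}\bigl(e^{l_j/2t}-e^{l_i/2t}\bigr).
\]
This is positive for all $\lambda$ and $t$. For fixed $\lambda$, it is asymptotic to a positive multiple of $t^{-n(n-1)/2}$. As $\Lambda(u)=1$, some $\Lambda(\chi_\lambda)$ is positive. Hence $\Lambda(\Theta_t)\ge c\,t^{-n(n-1)/2}$ for large $t$, a contradiction.
\end{proof}

\begin{corollary}\label{amalgam}
Let $H$ be a closed subgroup of two compact Lie groups $G_1$, $G_2$. They embed into a unitary group by homomorphisms which agree on $H$ if, and only if, their Lie algebras carry $\mathrm{Ad}$-invariant inner products which agree on $\mathfrak h$.
\end{corollary}
\begin{proof}
For necessity, pull back the trace form. Conversely, the pairs of invariant forms agreeing on $\mathfrak h$ make up a rational subspace, so the two inner products may be taken rational. By Lemma \ref{point}, after taking multiples and adding trivial summands, we find embeddings $\alpha_i:G_i\to U(n)$ with the same trace form on $H$. Apply Theorem \ref{matching} to their restrictions, and conjugate $W\circ\alpha_2$ so that it agrees with $W\circ\alpha_1$ on $H$.
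\end{proof}

If $\mathfrak h$ is simple, the condition can always be met by rescaling. Bergman showed that if amalgamation over a compact Lie group is always possible among compact Lie groups, then it is always possible among compact groups \cite[\S1]{Be}. So every $SU(n)$ is an amalgamation base for compact groups. This is the part of \cite[Question 20]{Be} left open in \cite{Th}.

\section{Construction of faithful representations}\label{sec:cells}

\begin{theorem}\label{existence}
Let $q$ be a rational polarization of $\G$. There is a faithful smooth representation $E$ of $\G$ such that $q(E)$ is a positive multiple of $q$.
\end{theorem}

We shall build $E$ one cell at a time. The first lemma reduces every obstruction on the boundary of a cell to Theorem \ref{matching}.

\begin{lemma}\label{sphere}
Let a compact Lie group $H$ act trivially on $S^d$, $d\ge0$. Let $F$ be an $H$-vector bundle of rank $n$ on $S^d$ with faithful fibres. Suppose that $q(F)\in H^4(S^d\times BH;\nQ)$ is pulled back from $BH$. Then, for some faithful representation $W$ of $U(n)$, the bundle $W(F)$ is the product of $S^d$ with an $H$-module.
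\end{lemma}
\begin{proof}
For $d=0$ this is Theorem \ref{matching}. Let $d>0$. The isotypic decomposition of an $H$-bundle gives it a class in $R(H)\otimes K(S^d)$. Two bundles with the same class become isomorphic once both are multiplied by $d$, since their nonzero multiplicity bundles are then in the stable range. This settles the case of odd $d$, where $\widetilde K(S^d)=0$.

Let $d=2j$, and let $b$ generate $\widetilde K(S^{2j})$. Write $[F]=V+(X-Y)b$. Here $V$ is the fibre, and $X$, $Y$ are $H$-modules, of dimensions $x$, $y$, whose irreducible summands occur in $V$. The hypothesis on $q(F)$ says that $c_1(X)=c_1(Y)$ rationally if $j=1$, and that $x=y$ if $j=2$. Choose $s\ge1$ and an $H$-module $Z$ with $sV\cong j(X\oplus Y)\oplus Z$.

If $j=1$, let $K=U(1)$, with defining module $A$, and let $B=A^*$. If $j\ge2$, let $K=SU(j)\times SU(j)$, and let $A$, $B$ be the defining modules of the two factors. Since $\pi_{2j-1}U(j)=\pi_{2j-1}U$, there is a principal $K$-bundle $P$ on $S^{2j}$ whose associated bundles have classes $[A_P]=j+sb$ and $[B_P]=j-sb$. The $H\times K$-module
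\[
R=(X\otimes A)\oplus(Y\otimes B)\oplus Z\oplus A\oplus B
\]
is faithful, and
\[
[R_P]=s[F]+2j,\qquad q(R)=s\,q(V)+q_K,\qquad q_K=(x+1)q(A)+(y+1)q(B).
\]
The mixed term $2c_1(X)c_1(A)+2c_1(Y)c_1(B)$ of $q(R)$ vanishes: by hypothesis if $j=1$, and because $K$ is semisimple otherwise.

There is a faithful $K$-module $N$ such that $N_P$ is stably trivial and $q(N)=m\,q_K$ for an integer $m\ge1$. For $j\le2$, take $N=(x+y+2)(A\oplus B)$ and $m=2$; this works because $q(A)=q(B)$ if $j=1$, and $x=y$ if $j=2$. For $j\ge3$, the formula $2\bigwedge^2A=A^2-\psi^2A$, together with $b^2=0$ and $\psi^2b=2^jb$, shows that $\bigwedge^2A_P$ has reduced class $(j-2^{j-1})sb$. Also $q(\bigwedge^2A)=(j-2)q(A)$. Put $A'=(2^{j-1}-j)A\oplus\bigwedge^2A$, and define $B'$ likewise. Then $N=(x+1)A'\oplus(y+1)B'$ works, with $m=2^{j-1}-2$.

The faithful $H\times K$-modules $R'=mR$ and $R''=msV\oplus N$ have the same trace form. Add trivial summands to make their dimensions equal, and then multiply both by $d$. Now $R'_P$ is isomorphic to a sum of copies of $F$ and of the trivial line bundle, while $R''_P$ is a product. Theorem \ref{matching}, applied to $H\times K$, gives a faithful $W'$ with $W'(R'_P)\cong W'(R''_P)$. The left side is $W(F)$ for a faithful $W$, and the right side is a product.
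\end{proof}

Fix a rational polarization $q$. Let $A\subset M$ be closed and invariant. We call a continuous representation $E$ of $\G|_A$ \emph{adapted} if it is faithful and $q(E)=c\,q|_A$ for some rational $c>0$.

\begin{lemma}\label{cell}
Let $G\ltimes V$ be a linear slice. Let $e$ be the image of a $G$-map $G/H\times D^k\to V$ which sends the boundary into $A$ and the interior bijectively onto $e\setminus A$. If $A$ carries an adapted representation, then so does $A'=A\cup\G\cdot e$.
\end{lemma}
\begin{proof}
The set $\G\cdot e$ is closed, by properness. So $A'$ is covered by the relatively open invariant sets $A'\cap\G\cdot V$ and $A'\setminus\G\cdot e$, the second of which lies in $A$. By Morita invariance, extending a representation from $A$ to $A'$ amounts to extending a $G$-bundle from $A\cap V$ over the attached cell. By excision and Morita invariance,
\begin{equation}\label{rel}
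H^*_\G(A',A)\cong H^*\bigl((D^k,S^{k-1})\times BH;\nQ\bigr).
\end{equation}

If $k=0$, we are adding a disjoint orbit, and we apply Lemma \ref{point} to it. Taking multiples makes the constants $c$ agree, and adding trivial summands makes the ranks agree.

Let $k\ge1$, and let $E$ be adapted on $A$. Replacing it with $E\oplus E^*$, we may assume that it has rank $n\ge2$ and $c_1(E)=0$. If $W$ is a faithful representation of $U(n)$, then $q(W)=a\,q(\nC^n)+a'c_1^2$ with rational $a$, $a'$, and restriction to $SU(n)$ shows that $a>0$. So $W(E)$ is adapted. The pullback of $E$ to $\{H\}\times S^{k-1}$ satisfies the hypotheses of Lemma \ref{sphere}, because $q$ extends over the cell. We may therefore assume that this pullback is a product, with faithful fibre $V_0$. A trivialization gives a faithful extension $E'$ to $A'$.

It remains to correct $q(E')$. By (\ref{rel}), the class $q(E')-c\,q|_{A'}$ comes from an element of $H^{4-k}(BH;\nQ)$. This group vanishes unless $k=2$ or $4$. In those cases it is spanned by the classes $\ch_{2-k/2}(\rho)$, where $\rho$ runs over the irreducible summands of $V_0$. For $k=4$ this is obvious. For $k=2$, the space $H^2(BH;\nR)$ is dual to $\mathfrak h^H$. An element of $\mathfrak h^H$ acts on each $\rho$ by a scalar. If all the $c_1(\rho)$ vanish on it, then it acts as zero on $V_0$, and so it is zero.

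Replace $E$ with $NE$, where $N\ge2$, and change the trivialization by a map $S^{k-1}\to\operatorname{Aut}_H(NV_0)$. This pinches a copy of $G/H\times S^k$ off the cell and places on it the bundle with that clutching map. The reduced class of this bundle can be any integer combination $\sum d_\rho\,\rho\,b$, where $b$ generates $\widetilde K(S^k)$. The effect on $q(NE')$ is to add the image of $\pm2\sum d_\rho\ch_{2-k/2}(\rho)$. For suitable $N$ and $d_\rho$, the new extension has class $Nc\,q|_{A'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Choose linear slices $G_i\ltimes V_i$, $1\le i\le s$, whose saturations cover $M$. Let $A_j(r)$ be the saturation of the union of the closed balls of radius $r$ in $V_1,\dots,V_j$. It is closed, $A_j(r+1)$ is a neighbourhood of it, and $A_s(r)=M$ for large $r$. We show by induction on $j$ that $A_j(r)$ carries an adapted representation for every $r$, starting from $A_0(r)=\varnothing$.

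Let $B\subset V_j$ be the closed ball of radius $r$. By Illman's theorem \cite[\S7]{Il}, $B$ has a finite $G_j$-CW structure whose cells lie over the simplices of a triangulation of $B/G_j$. Restricting the characteristic maps gives such a structure over any subdivision. We may thus assume that the subcomplex $Y$ formed by the closed cells meeting $A_{j-1}(r)$ lies in $A_{j-1}(r+1)$. By induction and restriction, $A_{j-1}(r)\cup\G\cdot Y$ carries an adapted representation. This set meets $B$ exactly in $Y$. Adding the remaining cells of $B$ in order of dimension, by Lemma \ref{cell}, we reach $A_j(r)$.

We now have a continuous adapted representation $E$ on $M$, and we smooth it in the usual way (compare \cite{Pa}). On each $\G\cdot V_i$ it is isomorphic to a smooth representation, being a product over $V_i$. Suppose it has smooth structures $E_1$, $E_2$ over two invariant open sets. On the overlap, approximate the identity by a smooth section of $\Hom(E_1,E_2)$, to within $1/2$ in operator norm. Averaging with a normalized Haar system \cite[\S2]{T1} gives a smooth intertwiner $g$ with $\|g-\mathrm{id}\|\le1/2$. Glue $E_1$ to $E_2$ along $g$. The result is continuously isomorphic to $E$: if $f_1,f_2$ is an invariant partition of unity, use $f_1+f_2g$ on $E_1$ and $f_1g^{-1}+f_2$ on $E_2$. Finitely many such steps finish the proof.
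\end{proof}

\section{Cohomological criterion for the smoothness of the bidual}\label{sec:main}

\begin{theorem}[Reflexivity]\label{reflexive}
For a proper Lie groupoid $\G$ with compact orbit space, the following are equivalent:
\begin{itemize}
\item[(i)] $\G$ is reflexive;
\item[(ii)] $\G$ has a faithful representation;
\item[(iii)] $\G$ is Morita equivalent to $U(n)\ltimes P$ for some $n$ and some compact $U(n)$-manifold $P$;
\item[(iv)] $\G$ is polarizable.
\end{itemize}
\end{theorem}
\begin{proof}
Assume (i). Take finitely many linear slices whose saturations cover $M$ and, by Theorem \ref{known}, a representation injective at the origin of each. Their sum is faithful, by (\ref{ker}). Conversely, (ii) implies (i) by Theorem \ref{known}. The equivalence of (ii) and (iii) is standard \cite[\S5]{T0}; one takes for $P$ the quotient of the unitary frame bundle by $\G$. If $E$ is faithful, then $q(E)$ is a polarization. Finally, (iv) implies (ii) by Lemma \ref{rational} and Theorem \ref{existence}.
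\end{proof}

\begin{definition}
A \emph{normal bundle of subgroups} of $\G$ is a collection $N$ of closed subgroups $N_x\subset\G_x$ which is stable under conjugation by arrows and constant on linear slices: on each slice $G\ltimes V$, one has $N_v=N_0$ for all $v\in V$. If the $N_x$ are tori, we call $N$ a \emph{normal bundle of tori}.
\end{definition}

The definition forces $N_0$ to act trivially on $V$. Near any base point, $\G$ is the pullback of a slice along a submersion, and there $N$ is a product bundle. So $N$ is a closed Lie subgroupoid, and $\G/N$ is a proper Lie groupoid with the same orbit space and with slices $(G/N_0)\ltimes V$. Its representations are those of $\G$ which are trivial on $N$.

A normal torus of a compact Lie group is central in the identity component. Hence the product of two normal bundles of tori is another one. The one of greatest fibre dimension therefore contains all the others. We denote it by $Z(\G)$.

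\begin{theorem}[Smoothness of the bidual]\label{main}
Let $\G$ be a proper Lie groupoid with compact, connected orbit space. Then $\TG$ is a Lie groupoid if, and only if, $\G/Z(\G)$ is polarizable. In that case $N=\Ker\pi$ is a normal bundle of tori, it is the smallest one with polarizable quotient, and $\TG\cong\G/N$.
\end{theorem}
\begin{proof}
Write $Z=Z(\G)$.

(Sufficiency.) By Theorem \ref{reflexive}, $\G/Z$ has a faithful representation. As a representation of $\G$ it has kernel $Z$, which acts trivially on the normal spaces. So $\TG$ is a Lie groupoid, by Theorem \ref{known}.

(Necessity.) Let $G\ltimes V$ be a linear slice. By Theorem \ref{known}, $N_0$ acts trivially on $V$. By (\ref{ker}), $N_v=N_0\cap G_v=N_0$. Thus $N$ is a normal bundle of subgroups, and so is the collection $N^\circ$ of its identity components. Closed subgroups of $G$ satisfy the descending chain condition, so a single representation has kernel $N_0$ at the origin. Summing over finitely many slices, we find a representation $E$ whose kernel is exactly $N$.

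Viewed on $\G/N^\circ$, this representation has finite isotropy kernels, so $q(E)$ is a polarization. By Theorem \ref{reflexive}, $\G/N^\circ$ has a faithful representation. Hence $N=N^\circ$. Next, $\G$ acts by conjugation on the complexified bundle of Lie algebras of $N$. Like every representation, this one is trivial on $N$. So the connected groups $N_x$ are tori, and $N\subset Z$.

The $Z$-invariant vectors in $(E\oplus E^*\oplus\nC)^{\otimes l}$ form a subrepresentation, as one sees on slices. On a slice, each irreducible representation of $G/Z_0$ is a representation of $G/N_0$, and so it occurs in this tensor power for all large $l$. For large $l$, the invariants are therefore a faithful representation of $\G/Z$. This proves that $\G/Z$ is polarizable.

We have seen that $\G/N$ is polarizable. If $\G/N'$ is polarizable too, then $N'$ is the kernel of a representation, and so $N\subset N'$. Finally, $\pi$ is a surjective submersion with kernel $N$, whence $\TG\cong\G/N$.
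\end{proof}

\subsection*{Applications and examples}

\begin{corollary}
Let $\mathcal H\to\G$ be a homomorphism of proper Lie groupoids with compact orbit spaces, whose kernel on each isotropy group is finite. If $\G$ is reflexive, then so is $\mathcal H$.
\end{corollary}
\begin{proof}
A polarization of $\G$ pulls back to a polarization of $\mathcal H$.
\end{proof}

When $\G$ is the trivial group, this recovers Pardon's theorem that compact orbifolds are global quotients \cite{Pa}. The next corollary is the conjecture of Tu, Xu and Laurent-Gengoux \cite[Conjecture 5.7]{TXL} in the case of reflexive groupoids. That case includes all actions of compact Lie groups on compact manifolds.

\begin{corollary}\label{twist}
Let $\G$ be reflexive, and let $\widetilde\G$ be a central extension of $\G$ by $S^1$ whose class in $H^3(B\G;\nZ)$ is torsion. Then $\widetilde\G$ is reflexive, and it has a nonzero representation on which $S^1$ acts with weight one.
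\end{corollary}
\begin{proof}
In the homotopy fibration $BS^1\to B\widetilde\G\to B\G$, the generator of $H^2(BS^1)$ transgresses to the class of the extension. So it extends to a class $u\in H^2(B\widetilde\G;\nQ)$. If $q$ polarizes $\G$, then $q+u^2$ polarizes $\widetilde\G$, which therefore has a faithful representation $E$. Take the part of weight one in a large tensor power of $E\oplus E^*\oplus\nC$.
\end{proof}

\begin{example}[A bidual which is not a Lie groupoid]
The existence of such an example is asked about in \cite[4.14]{T1} and in \cite{T2}. Let $U(2)$ act on $\mathfrak{su}(2)\cong\nR^3$ by conjugation. Away from the origin, restriction to a ray makes the action groupoid Morita equivalent to the trivial bundle of groups $T^2\times(0,\infty)$. Glue two copies of the action groupoid along
\[
(z,r)\mapsto(Az,1/r),\qquad A=\begin{pmatrix}1&1\\1&2\end{pmatrix}\in\operatorname{Aut}(T^2),
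\]
using the corresponding Morita bibundle as the manifold of arrows from the first copy to the second. The result is a proper Lie groupoid $\G$ over $\nR^3\sqcup\nR^3$, whose orbit space is a closed interval.

A normal bundle of tori lies in the centres of both copies of $U(2)$. These are distinct circles in $T^2$, so $Z(\G)$ is trivial. A polarization would give an inner product on $\nR^2$ invariant under the transposition $w$ of the coordinates and under $AwA^{-1}$. This is impossible, since $wAwA^{-1}$ has trace $3$. Hence $\TG$ is not a Lie groupoid. By \cite{T2}, there is no such example over a base of dimension less than three.
\end{example}

\begin{example}[A noncompact orbit space]\label{noncompact}
Let $X$ be a manifold with the homotopy type of the Moore space $M(\nQ,2)$, obtained by thickening a mapping telescope of $2$-spheres. Then $H^3(X;\nQ)=0$, while $H^3(X;\nZ)=\operatorname{Ext}(\nQ,\nZ)$ is nonzero and torsion free. A nonzero class $\delta$ in it defines a central $S^1$-extension of the groupoid of an open cover of $X$. This is a proper Lie groupoid, polarized by the class $u^2$ from the proof of Corollary \ref{twist}. A representation of rank $r$ and weight $k$ forces $rk\delta=0$, by taking determinants. So $S^1$ acts trivially in every representation, and the groupoid is not reflexive.
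\end{example}

\begin{problem}
Theorem \ref{main} computes $\Ker\pi$ only when the bidual is smooth. Is there a cohomological description of $\Ker\pi$ in general? It would also be of interest to bound the rank in Theorem \ref{existence}; our proof gives no bound.
\end{problem}

\end{document}
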